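\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\one}{{\mathbf 1}}
\newcommand{\oml}{\omega_{\mathrm{lg}}}
\newcommand{\oms}{\omega_{\mathrm{sm}}}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{On the Minkowski distances from few pins}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Roche-Newton and Rudnev showed that $N$ points of the Minkowski plane, not all on one null line, determine $\Omega(N/\log N)$ distinct distances. We prove that this many distances can already be measured from $\exp(O(\sqrt{\log N}))$ of the points. In particular, a single point determines $N\exp(-O(\sqrt{\log N}))$ distances.

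The one-pin bound holds over every field of characteristic zero. Both bounds hold in the Euclidean plane, where the one-pin bound supplies a rate for the recent weak pinned distance theorem. The proof is an induction on residue classes in a number field, weighted by the product formula.
\end{abstract}

\maketitle

\section{Introduction}

This paper strengthens the theorem of Roche-Newton and Rudnev \cite{RNR} on distinct Minkowski distances, by requiring that the distances be measured from very few points, called \emph{pins}. In light cone coordinates, the squared Minkowski distance between $p=(p_1,p_2)$ and $q=(q_1,q_2)$ is the rectangular area
$$
R(p,q)=(q_1-p_1)(q_2-p_2).
$$
Write $R(X,P)=\{R(p,q):p\in X,\,q\in P\}$, and $R(p,P)$ if $X=\{p\}$. Horizontal and vertical lines are called \emph{null}. A pair $(p,q)$ is null if $R(p,q)=0$, which includes the case $p=q$. The constants implied by $\ll,\gg,O,\Omega$ are absolute, and logarithms are natural.

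The main theorem of \cite{RNR} is that $|R(P,P)|\gg N/\log N$ for every set $P$ of $N$ points not contained in a null line. We prove the following.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. Let $P\subset\R^2$ be a set of $N\ge2$ points, not contained in a null line. For every integer $m\ge1$ there is a set $X\subseteq P$ of at most $m$ points such that
\begin{equation}\label{mainbd}
|R(X,P)|\gg\min\left\{mN e^{-C\sqrt{\log N}},\ \frac{N}{\log N}\right\}.
\end{equation}
The same bound holds for Euclidean distances, for any set of $N\geq 2$ points.
\end{theorem}

Taking $m=\lceil e^{C\sqrt{\log N}}\rceil$, one obtains the bound of \cite{RNR}, and that of Guth and Katz \cite{GK}, with $N^{o(1)}$ pins in place of $N$. Taking $m=1$ gives a pinned bound.

Theorem \ref{main} comes from an estimate for multiplicities. Let $\cE(P)$ be the set of ordered non-null pairs of points of $P$. For $(p,q)\in\cE(P)$, the \emph{fibre} of $(p,q)$ and its size are
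$$
F_P(p,q)=\{s\in P:R(p,s)=R(p,q)\},\qquad k_P(p,q)=|F_P(p,q)|.
$$

\begin{theorem}\label{mult}
There are absolute constants $c,C>0$ such that, for any field $\mathbb F$ of characteristic zero and any set $P\subset\mathbb F^2$ of $N\ge2$ points, at least $c|\cE(P)|$ pairs $(p,q)\in\cE(P)$ satisfy
$$
k_P(p,q)\le e^{C\sqrt{\log N}}.
$$
\end{theorem}

The Euclidean plane is included through the map $(a,b)\mapsto(a+ib,a-ib)$, under which $R$ becomes the squared distance and no two distinct points form a null pair. Some assumption on the field is needed, since every fibre in $\mathbb F_q^2$ has $q-1$ points.

\begin{corollary}\label{pins}
Let $P$ be as in Theorem \ref{mult}, with at most $a$ points on any null line. For $n\ge1$, the number of $p\in P$ with $|R(p,P)|\le n$ is $O(a+ne^{C\sqrt{\log N}})$. If $a<N$, then some $p\in P$ has
$$
|R(p,P)|\gg Ne^{-C\sqrt{\log N}}.
$$
Among any $N$ points of the Euclidean plane, all but $O(Ne^{-\sqrt{\log N}})$ determine at least $Ne^{-(C+1)\sqrt{\log N}}$ distances each.
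\end{corollary}

Let us compare these statements with earlier work. The proof in \cite{RNR}, like the one in \cite{GK}, uses the Elekes--Sharir framework \cite{ES} to count all pairs of congruent intervals. Pham, Shen, Tran and Xue \cite{PSTX} have recently carried this approach over to arbitrary fields, with the bound $N/\log^2N$ (for $N$ at most the characteristic, if that is positive). These results concern the full distance set. For Cartesian squares there is a pinned estimate, which is better than ours in that case: Roche-Newton \cite{RN} showed that every finite $A\subset\R$ with $|A|>1$ contains $a,b$ with $|(a+A)(b+A)|\gg|A|^2/\log|A|$.

For general sets in the Euclidean plane, the best pinned bound was for a long time $N^{0.8641}$, due to Katz and Tardos \cite{KT}. The closest work to ours is the weak pinned theorem of OpenAI \cite{OAI}. It states that, for fixed $\varepsilon>0$, all but $o(N^2)$ pairs have Euclidean fibres of size less than $N^\varepsilon$, so that all but $o(N)$ points determine $N^{1-\varepsilon}$ distances. Its proof passes to limits and gives no rate. Corollary \ref{pins} makes the conclusion about pins quantitative, and extends it to the Minkowski plane. Theorem \ref{mult} concerns a positive proportion of pairs, so it does not contain the statement of \cite{OAI} about almost all pairs.

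We take several ideas from \cite{OAI}:
\begin{itemize}
\item passing to a number field and reading the product formula as an identity for nested partitions;
\item using random grids, as in Arora \cite{Ar}, at the infinite places;
\item deleting points of low degree, and replacing giant cells by their complements;
\item estimating the variance between a fibre and the whole set, with separate treatment of large and bounded height.
\end{itemize}
The new ingredients are the inductive inequality of Proposition \ref{key}, the bound for the loss of multiplicity in Lemma \ref{loss}, and the direct lower bound for the variance in Lemma \ref{lower}, which replaces the limiting arguments. We use no theorem of \cite{OAI}.

The statement one would most like is that a single pin always determines $\Omega(N/\sqrt{\log N})$ distances. It would be sharp, as is shown by the points $(a+b\sqrt2,a-b\sqrt2)$ with integers $1\le a,b\le\sqrt N$, and the Landau--Bernays count of the values of a binary quadratic form. We do not prove it. Nor do we improve the order $N/\log N$ for the full distance set.

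\medskip
Here is the idea of the proof. A prime dividing $R(p,q)$ divides one of the two coordinate differences. Modulo that prime, the fibre of $(p,q)$ therefore lies on the two null lines through $p$. So restricting $P$ to the residue class containing $p$ and $q$ should cost only a constant factor in multiplicity. The product formula allows us to choose this class at random without favouring any pair. If nearly all fibres have at least $e^{L/2}$ points, a variance argument shows that with probability $\Omega(1)$ the class is smaller than $P$ by a factor $e^{L/4}$. The set is then exhausted in $O(L^{-1}\log N)$ steps, each costing a constant factor, and so $L\ll L^{-1}\log N$.

\section{Proof of Theorems \ref{main} and \ref{mult}}

\subsection{Pins and multiplicities}
We first deduce Theorem \ref{main} and Corollary \ref{pins} from Theorem \ref{mult}. Put $H=e^{C\sqrt{\log N}}$. We shall use the fact that, if $p$ is off a null line $\ell$, then $R(p,\cdot)$ is injective on $\ell$.

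\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal Q(P)$ count the quadruples of points of $P$ with $R(p,q)=R(p',q')\ne0$. We use the estimate $\mathcal Q(P)\ll N^3\log N$, which is \cite[Proposition 2.2]{GK} in the Euclidean case and \cite[Proposition 4]{RNR} in the Minkowski case. The latter proof passes to a subset with at least a quarter of the points, and that form is all we need.

In the Minkowski case we may assume that every null line contains fewer than $N/100$ points, since otherwise one pin off such a line suffices. Thus in both cases there is $P'\subseteq P$ with
$$
|P'|\geq N/4,\qquad |\cE(P')|\gg N^2,\qquad \mathcal Q(P')\ll N^3\log N.
$$
Theorem \ref{mult} provides a set $G\subseteq\cE(P')$ of $\Omega(N^2)$ pairs with $k_{P'}\le H$.

For $d\ne0$, let $\pi(d)$ be the proportion of $p\in P'$ with $d\in R(p,P')$. Choose $m$ pins from $P'$ independently and uniformly. The expected number of values they determine is at least
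\begin{equation}\label{rand}
\sum_{d\neq0}\bigl(1-(1-\pi(d))^m\bigr)\gg\sum_{d\ne0}\min\{1,m\pi(d)\}.
\end{equation}
Suppose that at least half of the pairs in $G$ have a value $d$ with $\pi(d)\ge1/m$. By the Cauchy--Schwarz inequality, the number of such values is $\gg|G|^2/\mathcal Q(P')\gg N/\log N$. Otherwise, since a value $d$ is taken by at most $\pi(d)NH$ pairs in $G$, we have $\sum_{\pi(d)<1/m}\pi(d)\gg N/H$. In either case \eqref{rand} gives \eqref{mainbd}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{pins}]
Let $Y$ be the set of pins with $|R(p,P)|\le n$. If $|Y|\ge4a$, then $|\cE(Y)|\ge|Y|^2/2$. Theorem \ref{mult}, applied to $Y$, then gives $|Y|^2\ll|Y|nH$, proving the first claim.

For the second claim, use a pin off the richest null line if $a$ exceeds a small constant multiple of $N$. Otherwise take $n$ to be a small multiple of $N/H$. The third claim is the case $a=1$. (The last two claims are trivial if the required $n$ is less than $1$.)
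\end{proof}

We shall prove Theorem \ref{mult} in a form suited to induction. Given $L$, put
$$
f(k)=\min\{\log k,L\}.
$$

\begin{proposition}\label{key}
There are absolute constants $\varepsilon,A,L_0>0$ such that, for every $L\ge L_0$ and every finite nonempty set $P$ in the plane over a field of characteristic zero,
\begin{equation}\label{keyineq}
\sum_{(p,q)\in\cE(P)}f(k_P(p,q))\le|\cE(P)|\left((1-\varepsilon)L+\frac AL\log|P|\right).
\end{equation}
\end{proposition}

Take $L=\max\{L_0,\sqrt{2A\varepsilon^{-1}\log N}\}$. The mean of $f(k_P)$ is then at most $(1-\varepsilon/2)L$, so a proportion at least $\varepsilon/2$ of the pairs have $k_P<e^L$. This is Theorem \ref{mult}. It remains to prove the proposition.

\subsection{A smallest counterexample}
The constants will be chosen at the end, with $\varepsilon\le1/12$ and $L_0\ge1/\varepsilon$. No implied constant below depends on $\varepsilon$, $A$ or $L$. Put
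$$
\eta=e^{-L/4},
$$
which we may assume to be smaller than any given absolute constant. Call a non-null pair \emph{rich} if $k_P\ge\eta^{-2}$, and \emph{poor} otherwise.

Fix $L$, and let $P$ violate \eqref{keyineq} with $N=|P|$ as small as possible. Then $\cE(P)\ne\emptyset$. Write $\Lambda=(1-\varepsilon)L+AL^{-1}\log N$.

\begin{lemma}\label{minimal}
Each point of $P$ occurs in at most $6\varepsilon N$ poor pairs, and forms a null pair with at most $6\eta^2N$ points of $P$.
\end{lemma}

\begin{proof}
Let $\deg s$ be the number of points forming a non-null pair with $s$. The sum of $f(k_P)-\Lambda$ over $\cE(P)$ is positive. By minimality, the corresponding sum for $P\setminus\{s\}$ is not.

Deleting $s$ removes $2\deg s$ pairs. It also shrinks one fibre at each of $\deg s$ pins. If such a fibre had $k>1$ points, the contribution of its remaining pairs falls by at most $(k-1)\log\frac{k}{k-1}\le1$. Hence
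$$
\sum_{\text{pairs containing }s}(f(k_P)-\Lambda)+\deg s>0.
$$
It follows that $\deg s>0$ and
$$
\sum_{\text{pairs containing }s}(L-f(k_P))<(2\varepsilon L+1)\deg s\le3\varepsilon L\deg s.
$$
Every term on the left is nonnegative, and a poor pair contributes more than $L/2$. So $s$ is in fewer than $6\varepsilon\deg s$ poor pairs. In particular rich pairs exist, and $N\ge\eta^{-2}$.

Let a null line $\ell$ contain $a\geq1$ points of $P$. Then $a<N$. The number of rich pairs $(p,s)$ with $s\in\ell$ is at least
$$
\tfrac12\sum_{s\in\ell\cap P}\deg s\ge\tfrac12(N-a)(a-1).
$$
Each such $p$ is off $\ell$ and has at most $\eta^2N$ rich fibres, each meeting $\ell$ at most once. Hence $a\le2\eta^2N+1\le3\eta^2N$. There are two null lines through each point, which proves the second claim.
\end{proof}

We may suppose that $P$ is defined over a number field $\mathbb K$. Indeed, consider the $\mathbb Q$-algebra generated by the coordinates, together with the inverses of all nonzero elements of the form $p_i-q_i$ or $R(p,q)-R(p',q')$. By the Nullstellensatz, its quotient by a maximal ideal is a number field. Passing to this quotient preserves the distinctness of the points, the null pairs and the fibres.

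\subsection{Cells}
For a place $v$ of $\mathbb K$, let $|\cdot|_v$ extend the usual real or $p$-adic absolute value on $\mathbb Q$, and give $v$ the weight $\sigma_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$. The infinite places have total weight $1$. The product formula \cite[Section 1.4]{BG} says that
$$
\sum_v\sigma_v\log|a|_v=0\qquad(a\in\mathbb K^\times).
$$
At the infinite places we need an ultrametric substitute for $|\cdot|_v$. The following construction is the one in \cite{OAI}.

\begin{lemma}\label{grid}
There is a random symmetric function $G$ on $\C\times\C$, equal to $+\infty$ on the diagonal, such that:

(i) for each $t\in\R$, the relation $G>t$ is an equivalence relation, and each of its classes is a union of four classes of the relation $G>t+\log2$;

(ii) for $\zeta\ne\zeta'$, the variable $G(\zeta,\zeta')+\log|\zeta-\zeta'|$ has mean $0$ and variance $O(1)$.
\end{lemma}

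\begin{proof}
Choose the direction of the axes uniformly, and choose $\tau$ uniformly in $[0,\log2)$. Take a uniformly shifted grid of half-open squares of side $e^\tau$. Obtain finer grids by repeated bisection, and coarser ones by repeatedly choosing at random one of the four ways of merging squares into $2\times2$ blocks. Each grid is then uniformly shifted. Let $G_0(\zeta,\zeta')$ be minus the logarithm of the smallest side of a square containing both points. Then $G_0$ satisfies (i).

Let $l$ be the largest side less than $e^{-t}$, and let $(a,b)$ be the coordinates of $\zeta-\zeta'$ in the chosen axes. The probability that $G_0>t$ is the mean of $(1-|a|/l)_+(1-|b|/l)_+$. The law of $le^t\in[1/2,1)$ does not depend on $t$. So this probability depends only on $r=|\zeta-\zeta'|e^t$. It vanishes for $r\ge\sqrt2$ and is at least $1-3r$. Thus $G_0+\log|\zeta-\zeta'|$ has a fixed law with exponential tails. Subtracting its mean from $G_0$ gives $G$.
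\end{proof}

Discard the finite places at which all nonzero coordinate differences are units. Form a finite measure space $(\mathcal P,dw)$ as follows. Each remaining finite place $v$ is an atom of mass $\sigma_v$. Each infinite place $v$ contributes a copy of the probability space of Lemma \ref{grid}, with total mass $\sigma_v$. For $w\in\mathcal P$ lying over $v$, and $i=1,2$, put
$$
g_i^w(p,q)=\begin{cases}-\log|p_i-q_i|_v,&v\text{ finite},\\ G(p_i,q_i),&v\text{ infinite},\end{cases}
$$
where in the second case $\mathbb K$ is embedded in $\C$ by $v$. We often omit the superscript $w$. For a non-null pair, write
\begin{equation}\label{delta}
g_1+g_2=\delta+\xi,\qquad \delta(p,q)=-\log|R(p,q)|_v.
\end{equation}
Then $\delta$ is constant on each fibre, and $\xi$ vanishes at finite places. Also
$$
\int\delta\,dw=\int\xi\,dw=0,\qquad\int\xi^2\,dw\ll1.
$$

Let $B_i(p,t)$ be the class of $p$ in $P$ under the equivalence relation $g_i>t$. A \emph{cell} is a class different from $P$, labelled by $(w,i,t)$. Let $\omega^w$ be the measure on cells given by counting the classes, integrating over $t$ and summing over $i$. Put $\omega=\int\omega^w\,dw$.

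If $m_i^w$ is the minimum of $g_i^w$ on $P\times P$, the classes are cells exactly when $t\ge m_i^w$. So the $\omega^w$-measure of the cells containing a non-null pair is $g_1+g_2-m_1-m_2$. Integrating, we find a number $h$ such that
\begin{equation}\label{design}
\omega\{B:p,q\in B\}=h\qquad\text{for all }(p,q)\in\cE(P).
\end{equation}

\subsubsection*{Notation}
Let $\mu$ be the uniform probability measure on $P$, and let $x,y,z$ be independent points with law $\mu$. The symbol $\E^*$ denotes expectation after multiplying by the indicator that $(x,y)$ is non-null. Inside $\E^*$, we write $\lambda$ for the uniform probability measure on $F_P(x,y)$. Given $x$ and the fibre, $y$ has law $\lambda$. We use this repeatedly to pass between $y$ and an average over $\lambda$.

A cell is \emph{large} if $\mu(B)\ge\eta$, \emph{small} otherwise, and \emph{giant} if $\mu(B)>2/3$. Let $\oml$ and $\oms$ be the restrictions of $\omega$ to the large and the small cells. By Lemma \ref{minimal}, no large cell lies on a null line, so $\oml$ is a finite measure. Put $u(p,q)=\oms\{B:p,q\in B\}$ and
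\begin{align*}
U&=\E^*u(x,y),\\
W&=\int\mu(B)^2(1-\mu(B))\,d\oml,\\
V&=\E^*\int_{B\ni x}(\lambda(B)-\mu(B))^2\,d\oml,\\
T&=\E^*\int_{B\ni x,y}\min\{L,\log(1/\lambda(B))\}\,d\omega.
\end{align*}
The quantity $T$ measures the multiplicity lost on passing to a cell. Our aim is to show that $T\ll U$.

We record some elementary facts. First,
\begin{equation}\label{Wbig}
W\gg1.
\end{equation}
Indeed, over an infinite place, let $t_0$ be the supremum of the levels at which some class of $g_1$ has measure greater than $1/2$. By Lemma \ref{grid}(i), at each level in $(t_0,t_0+\log2)$ there is a cell with measure in $[1/8,1/2]$.

Next, truncate $g_i$ by setting
$$
\gamma_i(p,q)=\min\bigl\{g_i(p,q),\ \sup\{t:\mu(B_i(p,t))\ge\eta\}\bigr\},\qquad\Gamma=\gamma_1+\gamma_2.
$$
The set $\{q:\gamma_i(p,q)>t\}$ equals $B_i(p,t)$ if that class has measure at least $\eta$, and is empty otherwise. Hence $\gamma_i$ is finite and symmetric, and
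\begin{equation}\label{Gamma}
\Gamma^w(p,q)=m_1^w+m_2^w+\oml^w\{B:p,q\in B\}.
\end{equation}
Counting the large cells that contain $x$ and exactly one of $y,z$ gives
\begin{equation}\label{spread}
\sum_{i=1}^2\int\E|\gamma_i(x,y)-\gamma_i(x,z)|\,dw=2W,
\end{equation}
and the same identity holds for each $w$ separately. By \eqref{delta},
\begin{equation}\label{error}
\int\E^*|\Gamma(x,y)-\delta(x,y)|\,dw\le U+O(1).
\end{equation}

Finally, let $b_i^w(p)$ be the $\omega^w$-measure of the giant cells of coordinate $i$ that do not contain $p$, and let
$$
d(p)=\int|\one_B(p)-\mu(B)|\,d\oml.
$$
From the definition of $W$,
\begin{equation}\label{bd}
\int\E\,b_i(x)\,dw\ll W,\qquad \E\,d(x)\le2W/\eta.
\end{equation}

\subsection{The loss of multiplicity}

\begin{lemma}\label{loss}
$T\ll U+W$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the cells of the first coordinate. Fix $w$, the pin $x$ and the fibre. Write $\mu(t)$ and $\lambda(t)$ for the two measures of $B_1(x,t)$. We must bound the average of
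\begin{equation}\label{lossint}
\int\lambda(t)\min\{L,\log(1/\lambda(t))\}\,dt.
\end{equation}

Let $t_2$ be the supremum of the levels at which some class of $g_2$ has measure greater than $2/3$. These classes are nested, and $p$ belongs to the one at level $t$ whenever $t<t_2-b_2(p)$. Therefore
$$
g_2(x,y)\ge t_2-b_2(x)-b_2(y).
$$
Put $\tau=\delta(x,y)-t_2+b_2(x)$. This depends on $y$ only through its fibre. By \eqref{delta},
\begin{equation}\label{tau}
\begin{aligned}
(g_1(x,y)-\tau)_+&\le b_2(y)+|\xi|,\\
(\tau-g_1(x,y))_+&\le(g_2(x,y)-t_2)_++b_2(x)+|\xi|.
\end{aligned}
\end{equation}
The term $(g_2-t_2)_+$ is at most the measure of the non-giant cells containing $x$ and $y$, whose integrated mean is at most $3W+U$. Using \eqref{Wbig} and \eqref{bd}, we obtain
\begin{equation}\label{tauL1}
\int\E^*|g_1(x,y)-\tau|\,dw\ll U+W.
\end{equation}
We split the levels in \eqref{lossint} into three ranges.

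\smallskip
(i) $t<\tau$. Here we use $\lambda\log(1/\lambda)\le1-\lambda$. The integral of $1-\lambda(t)$ over this range is the $\lambda$-average of $(\tau-g_1(x,\cdot))_+$, so \eqref{tauL1} applies.

\smallskip
(ii) $t>\tau$ and $\mu(t)<\eta$. By \eqref{tau}, the contribution is at most
$$
L\int\E^*\bigl[(b_2(y)+|\xi|)\one\{x,y\text{ share a small cell of }g_1\}\bigr]\,dw.
$$
For fixed $w$ and $y$, the event has probability less than $\eta$. Applying Cauchy--Schwarz to the term with $\xi$, we get $O(L\eta W+L\sqrt\eta)=O(W)$.

\smallskip
(iii) $t>\tau$ and $\mu(t)\ge\eta$. Here we use
$$
\lambda(t)\log(1/\lambda(t))\le\lambda(t)\log(1/\mu(t))+\mu(t).
$$
The integral of the last term over this range equals
$$
\E_z(\gamma_1(x,z)-\tau)_+\le\E_z|\gamma_1(x,z)-\gamma_1(x,y)|+(g_1(x,y)-\tau)_+,
$$
which contributes $O(U+W)$ by \eqref{spread} and \eqref{tauL1}.

For the other term, let $\rho(x,y)=\mu\{s:g_1(y,s)\ge g_1(y,x)\}$. If $t<g_1(x,y)$, then $\mu(t)\ge\rho(x,y)$. By \eqref{tau}, this term therefore contributes at most
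$$
\int\E^*\bigl[(b_2(y)+|\xi|)\log(1/\rho(x,y))\bigr]\,dw.
$$
For fixed $w$ and $y$, the probability that $\rho(x,y)\le r$ is at most $r$. So the first two moments of $\log(1/\rho)$ over $x$ are at most $1$ and $2$. The last display is thus $O(W+1)=O(W)$.
\end{proof}

\subsection{The variance of the fibres}
The upper bound for $V$ uses the fact that nearly all pairs are rich.

\begin{lemma}\label{upper}
$V\ll U+(\varepsilon+\eta)W$.
\end{lemma}

\begin{proof}
Put
$$
\kappa(p,q)=\int\bigl(\one_B(p)\one_B(q)-\mu(B)^2\bigr)\,d\oml.
$$
Then $\E\kappa(x,y)=0$ and $|\kappa(p,q)|\le d(p)+d(q)$. By \eqref{design}, there is a constant $\kappa_0$ such that
$$
\kappa(p,q)=\kappa_0-u(p,q)\qquad\text{for all }(p,q)\in\cE(P).
$$
Lemma \ref{minimal} and \eqref{bd} give
\begin{equation}\label{nullk}
\E\bigl[\one\{R(x,y)=0\}(d(x)+d(y))\bigr]\ll\eta W.
\end{equation}
Since $\E\kappa=0$ and most pairs are non-null, it follows that $|\kappa_0|\ll U+\eta W$.

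Consider first a rich fibre, with uniform measure $\lambda$. Expanding the square,
$$
\int(\lambda(B)-\mu(B))^2\,d\oml=\E_{\lambda\times\lambda}\kappa-2\E_{\lambda\times\mu}\kappa.
$$
Two distinct points of a fibre form a non-null pair, and the diagonal has $\lambda\times\lambda$-measure at most $\eta^2$. Hence
$$
\E_{\lambda\times\lambda}\kappa\le|\kappa_0|+2\eta^2\E_\lambda d.
$$
Moreover, $-\kappa(p,q)$ is at most $|\kappa_0|+u(p,q)$ on non-null pairs, and at most $d(p)+d(q)$ on null ones. Now average over the rich fibres, using \eqref{bd} and \eqref{nullk}. Their contribution to $V$ is $O(U+\eta W)$.

For the poor fibres, use $(\lambda(B)-\mu(B))^2\le\E_\lambda|\one_B-\mu(B)|$. Their contribution is at most
$$
\E^*\left[\one\{(x,y)\text{ poor}\}\int\one_B(x)|\one_B(y)-\mu(B)|\,d\oml\right].
$$
For $i,j\in\{0,1\}$ and $r\in[0,1]$, a check of the cases shows that
$$
i|j-r|\le ij-r^2+2r|i-r|+2r|j-r|.
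$$
So the inner integral is at most $\kappa(x,y)+2S(x)+2S(y)$, where
$$
S(p)=\int\mu(B)|\one_B(p)-\mu(B)|\,d\oml,\qquad\E S(x)=2W.
$$
On non-null pairs $\kappa\le\kappa_0$, and each point occurs in at most $6\varepsilon N$ poor pairs. The poor fibres therefore contribute at most $|\kappa_0|+24\varepsilon W$.
\end{proof}

The lower bound makes no use of richness.

\begin{lemma}\label{lower}
$W\ll U+V$.
\end{lemma}

\begin{proof}
{\sf Step 1.} We show that
\begin{equation}\label{step1}
W\ll\int M^w\,dw,\qquad M^w=\E|\Gamma^w(x,y)-\Gamma^w(x,z)|.
\end{equation}
Fix $w$. Given disjoint sets $Y_j\subseteq P$, put
$$
\Psi(p,q)=\sum_j(\one_{Y_j}(p)-\mu(Y_j))(\one_{Y_j}(q)-\mu(Y_j)).
$$
Then $|\Psi|\le2$ and $\E_y\Psi(p,y)=0$ for every $p$. By \eqref{Gamma},
\begin{equation}\label{test}
\begin{aligned}
\int\sum_j\bigl(\mu(B\cap Y_j)-\mu(B)\mu(Y_j)\bigr)^2d\oml^w
&=\E\bigl[(\Gamma(x,y)-\Gamma(x,z))\Psi(x,y)\bigr]\\
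&\le2M^w.
\end{aligned}
\end{equation}

For each coordinate we make two choices of the sets $Y_j$. First take the maximal non-giant cells of that coordinate. A non-giant cell $B$ of that coordinate lies in one of them, so the integrand in \eqref{test} is at least $\mu(B)^2/9$. Second, take a single set $Y_1$, the complement of the smallest class of measure greater than $2/3$. For a giant cell $B$ of that coordinate, $P\setminus B\subseteq Y_1$, so the integrand is at least $\frac49(1-\mu(B))^2$.

Let $o(p,q)$ be the $\oml^w$-measure of the non-giant cells containing both points, plus that of the giant cells containing neither. We have just shown that $\E\,o(x,y)\ll M^w$. With $b=b_1+b_2$, \eqref{Gamma} reads
$$
\Gamma(p,q)=\mathrm{const}+o(p,q)-b(p)-b(q).
$$
The function $b\geq0$ vanishes on the intersection of two sets of measure greater than $2/3$. Therefore
$$
\tfrac13\E\,b(y)\le\E|b(y)-b(z)|\le M^w+2\E\,o(x,y)\ll M^w.
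$$
The contribution of $w$ to $W$ is at most $\E\,o(x,y)+\E\,b(y)$, and \eqref{step1} follows.

\medskip
{\sf Step 2.} We show that
\begin{equation}\label{step2}
W\ll U+V+1.
\end{equation}
For a probability measure $\nu$ and a real function $\phi$ on $P$, let $\nu[\phi]$ be the function $t\mapsto\nu\{\phi>t\}$. Let $\|\cdot\|$ be the norm in $L^2(\R)$.

Fix $w$ and a pin $p$, and put $\alpha=\gamma_1(p,\cdot)$, $\beta=\gamma_2(p,\cdot)$. Let $F$ be a fibre at $p$, with uniform measure $\lambda$, and let $\delta_F$ be the value of $\delta(p,\cdot)$ on $F$. Then
$$
V_F:=\int_{B\ni p}(\lambda(B)-\mu(B))^2d\oml^w=\|\lambda[\alpha]-\mu[\alpha]\|^2+\|\lambda[\beta]-\mu[\beta]\|^2.
$$
The last norm is unchanged if $\beta$ is replaced by $\delta_F-\beta$. Bounding a square by an absolute value, we also have
$$
\|\lambda[\alpha]-\lambda[\delta_F-\beta]\|^2\le\E_\lambda|\alpha+\beta-\delta_F|.
$$
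By the triangle inequality,
$$
\|\mu[\alpha]-\mu[\delta_F-\beta]\|^2\le J_F:=3V_F+3\E_\lambda|\Gamma(p,\cdot)-\delta_F|.
$$
If $F'$ is another fibre at $p$ and $\Delta=|\delta_F-\delta_{F'}|$, we deduce that
$$
\int\mu\{t<\beta\le t+\Delta\}^2\,dt=\|\mu[\delta_F-\beta]-\mu[\delta_{F'}-\beta]\|^2\le2(J_F+J_{F'}).
$$

Let $\sigma=\E|\beta(y)-\beta(z)|$. By Markov's inequality, $\beta$ lies within $2\sigma$ of its mean with probability at least $1/2$. So the integral of $\mu\{t<\beta\le t+\Delta\}$ over a suitable interval of length $4\sigma+\Delta$ is at least $\Delta/2$. Cauchy--Schwarz now gives $\Delta^2\le8(4\sigma+\Delta)(J_F+J_{F'})$, whence
$$
\Delta\ll\sqrt{\sigma(J_F+J_{F'})}+J_F+J_{F'}.
$$

Apply this with $p=x$, $F=F_P(x,y)$ and $F'=F_P(x,z)$, on the event that both pairs are non-null. Take expectations and integrate over $w$. By \eqref{spread}, $\sigma$ integrates to at most $2W$. By \eqref{error}, $J_F$ and $J_{F'}$ integrate to $O(Z)$, where $Z=U+V+1$. Replacing $\delta$ by $\Gamma$ in $\Delta$ costs a further $O(Z)$. So these triples contribute $O(\sqrt{WZ}+Z)$ to $\int M^w\,dw$.

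For every triple, $\int|\Gamma(x,y)-\Gamma(x,z)|\,dw\le d(y)+d(z)$. Given $y$ and $z$, the probability that $x$ forms a null pair with one of them is at most $12\eta^2$. By \eqref{bd}, the remaining triples contribute $O(\eta W)$. Thus \eqref{step1} gives $W\ll\sqrt{WZ}+Z+\eta W$, which proves \eqref{step2} for small $\eta$.

\medskip
{\sf Step 3.} If $U+V\geq1$, the lemma follows from \eqref{step2}. So suppose that $U+V<1$, in which case $W\ll1$. It suffices to prove that $U+V\gg1$.

Write $U=\sum_v\sigma_vU_v$ and $W=\sum_v\sigma_vW_v$, according to the place of the cell. By Markov's inequality, infinite places of total weight at least $1/2$ satisfy $U_v+W_v\ll1$. Fix such a place, and write $\E_G$ for expectation over the grid. Put
$$
l_i(p,q)=-\log|p_i-q_i|_v,\qquad e_i=\E_G\E\,\gamma_i(x,y).
$$
For a non-null pair, $l_i=\E_Gg_i$, and $g_i-\gamma_i\geq0$ measures the small cells of coordinate $i$ containing the pair. Using the symmetry of $\gamma_i$ and the local form of \eqref{spread}, we get
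$$
\E^*|l_i(x,y)-e_i|\le U_v+4W_v\ll1.
$$

Call a pair \emph{ordinary} if it is non-null and $|l_i-e_i|\le D_0$ for $i=1,2$. If $D_0$ is a large enough absolute constant, at least $95\%$ of all pairs are ordinary. At least half of the points are then \emph{central}, meaning that they form an ordinary pair with at least $0.9N$ points. Two central points have a common such partner, so their $i$th coordinates differ by at most $2e^{D_0-e_i}$ in $|\cdot|_v$.

Choose an absolute constant $D\ge6D_0$ so large that the variable in Lemma \ref{grid}(ii) has absolute value less than $D/6$ with probability at least $0.9$. The central points can be divided into $O(1)$ groups, within each of which $l_i\ge e_i+D$ for both $i$. By Cauchy--Schwarz, $x$ and $y$ lie in the same group with probability $\Omega(1)$. Null pairs have probability at most $6\eta^2$. So with probability $\Omega(1)$,
\begin{equation}\label{event}
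x\text{ is central},\qquad R(x,y)\ne0,\qquad\delta(x,y)\ge e_1+e_2+2D.
\end{equation}
This event depends only on the pin and the fibre, and not on the grid.

Fix a pin and a fibre satisfying \eqref{event}. Since $l_1+l_2=\delta$, there is an $i$ such that at least half of the points $s$ of the fibre have $l_i(x,s)\ge e_i+D$. Let $e_i+D/3\le t\le e_i+2D/3$ and $B=B_i(x,t)$. Each of these points $s$ lies in $B$ with probability at least $0.9$. Each ordinary partner of $x$ lies in $B$ with probability at most $0.1$. Hence
$$
\E_G(\lambda(B)-\mu(B))\ge0.45-0.2=\tfrac14.
$$
The difference $\lambda(B)-\mu(B)$ is zero if $B=P$. It is at most $\lambda(B)$ if $B$ is small, and at most $\frac18+2(\lambda(B)-\mu(B))^2$ if $B$ is large. Therefore
$$
\E_G\bigl[\one\{B\text{ small}\}\lambda(B)+2\cdot\one\{B\text{ large}\}(\lambda(B)-\mu(B))^2\bigr]\ge\tfrac18.
$$
Integrate over $t$, over the event \eqref{event}, and over the chosen places. Since $U=\E^*\int_{B\ni x}\lambda(B)\,d\oms$, we obtain $U+2V\gg1$.
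\end{proof}

\subsection{Proof of Proposition \ref{key}}
Lemmas \ref{upper} and \ref{lower} give $W\ll U+(\varepsilon+\eta)W$. Fix $\varepsilon$ small enough, and then $L_0$ large enough, that this implies $W\ll U$. Then $h\ge U>0$ by \eqref{Wbig}. By Lemma \ref{loss}, there is an absolute constant $A_0$ with
$$
T\le A_0U.
$$
None of these constants depends on $A$, so we may set $A=4A_0$.

If a cell $B$ contains a non-null pair $(p,q)$, and $\lambda$ is the uniform measure on $F_P(p,q)$, then $k_B(p,q)=\lambda(B)k_P(p,q)$. Hence
$$
f(k_P(p,q))-f(k_B(p,q))\le\min\{L,\log(1/\lambda(B))\}.
$$
Every cell is a proper subset of $P$, and so satisfies \eqref{keyineq}. Using \eqref{design} twice, and the fact that $\log(1/\mu(B))\ge L/4$ for small cells, we get
\begin{align*}
h\sum_{\cE(P)}f(k_P)&=\int\sum_{\cE(B)}f(k_P)\,d\omega
\le\int\sum_{\cE(B)}f(k_B)\,d\omega+N^2T\\
&\le\int|\cE(B)|\left(\Lambda-\frac AL\log\frac1{\mu(B)}\right)d\omega+N^2T\\
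&\le h\Lambda|\cE(P)|-\frac A4N^2U+N^2T\\
&\le h\Lambda|\cE(P)|.
\end{align*}
Dividing by $h$ shows that $P$ satisfies \eqref{keyineq}, a contradiction. This proves Proposition \ref{key}, and with it Theorems \ref{main} and \ref{mult}. \qed

\begin{remark}
The factor $e^{C\sqrt{\log N}}$ comes from the diagonal term in Lemma \ref{upper}: a fibre with $k$ points only controls cells of measure well above $1/k$. To reach a power of $\log N$ by this induction, one would want $W\ll U$ with small cells redefined as those of measure less than $N^{-c}$. We have not proved this.
\end{remark}

\end{document}
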